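\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Herm}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Sums of self-commutators and moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Lin, a matrix whose self-commutator is small in the
operator norm is close to a normal matrix, uniformly in the dimension.
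We prove the analogous statement for a sum of any number of
self-commutators. As soon as there are two terms, more is true: any
traceless hermitian matrix $H$ can be added to the sum by changing two
of the matrices by at most $C\|H\|^{1/2}$, where $C$ is an absolute
constant. The exponent is optimal. We deduce these results from a
theorem on the uniform openness of the moment maps of wild quivers.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to extend the theorem on almost commuting
hermitian matrices from one commutator to sums of commutators.
Rosenthal \cite{Ro} and Halmos \cite{Ha} asked whether two hermitian
contractions which almost commute in the operator norm are close to a
commuting pair, with estimates that do not depend on the size of the
matrices. Equivalently, is a contraction $T$ with small self-commutator
$[T,T^*]$ close to a normal matrix? The question was answered
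affirmatively by Lin \cite{Lin}. A short proof is due to Friis and
R{\o}rdam \cite{FR}, quantitative versions were studied by Hastings
\cite{Has}, and Kachkovskiy and Safarov \cite{KS} obtained the optimal
bound $C\|[T,T^*]\|^{1/2}$ for the distance. The obvious generalizations
are false: there are counterexamples for two unitary matrices \cite{Vo},
for three hermitian matrices \cite{Da} and for two arbitrary
contractions \cite{Ch}.

Symplectic geometry suggests a different generalization. Up to a
constant factor, $[T,T^*]$ is the moment map for the conjugation action
of the unitary group on matrices. For the action on $d$-tuples of
matrices the moment map is
\begin{equation} \nonumber
\mu(T_1,\dots,T_d)=[T_1,T_1^*]+\dots+[T_d,T_d^*] \ ,
\end{equation}
and every quiver has a moment map of the same form \cite{Ki}. Is an
approximate zero of $\mu$ close to a zero, uniformly in the dimension?
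For $d\geq 2$, Lin's theorem does not apply, because the individual
matrices may be far from normal. We know of no earlier answer to this
question, with or without a rate. The closest results concern two other
moment maps. For the Paulsen problem and for operator scaling there are
bounds in the Hilbert--Schmidt norm \cite{KLLR}, \cite{HM}, \cite{KLR}.
For products of unitary commutators, which are the group-valued moment
maps of \cite{AMM}, there is a topological obstruction in the operator
norm \cite{Kaz}; when it vanishes, Willett \cite{Wi} proved a weak form
of stability in which the dimension is allowed to grow.

We show that the answer is affirmative for every $d$, with the optimal
exponent $1/2$ and without enlarging the matrices. For $d\geq 2$ we
prove that $\mu$ is uniformly open: for any tuple $T$ and any traceless
hermitian matrix $H$, the equation
\begin{equation} \nonumber
\mu(T+K)=\mu(T)+H
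\end{equation}
has a solution with $\max_j\|K_j\|\leq C\|H\|^{1/2}$. Here $C$ is
independent of $d$, of the dimension and of $T$. This stronger statement
is false for $d=1$, and its proof does not use Lin's theorem. The same
estimate holds for any quiver, under a numerical condition on the
dimension vector. For a connected symmetric quiver, it holds uniformly
on each closed subcone of the interior of the fundamental region, and
it fails outside that region.

Our main tools are a random perturbation and a fixed point theorem.
The idea of perturbing at random before solving a moment map equation
comes from the work of Kwok, Lau, Lee and Ramachandran \cite{KLLR},
where the perturbation is followed by a gradient flow. We use no flow.
The perturbed tuple only serves as the point of tangency of a concave
lower bound for each component of $\mu$. What we need from it is a
metric form of dimension expansion \cite{LZ}. The count of parameters
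behind this property is the one by which Reineke \cite{Re} showed that
generic representations of certain quivers are dimension expanders.

Section 2 contains the definitions, the condition on the dimension
vector, and examples showing that some condition is needed. In Section 3
we prove that every representation, however large its norm, lies within
bounded distance of an expanding one. In Section 4 we convert expansion
into a lower bound for the derivatives of the components of the moment
map in triangular directions. The openness theorem is proved in
Section 5, where we also derive its consequences for sums of
commutators.

\section{Quivers and moment maps}

In this section we fix our notation and introduce the class of dimension
vectors to which our results apply. Vector spaces are complex, hermitian
and finite-dimensional unless otherwise stated. We write $\|M\|$,
$\|M\|_1$ and $\|M\|_2$ for the operator, trace and Hilbert--Schmidt
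norms, $s_1(M)\geq s_2(M)\geq\dots$ for the singular values, and $P_E$
for the orthogonal projection onto a subspace $E$.

\subsection{The moment map of a quiver}

Let $Q$ be a finite quiver, with set of vertices $I$ and with $r$
arrows. An arrow $a$ goes from $t(a)$ to $h(a)$. Loops and multiple
arrows are allowed. Let $V=\bigoplus_{i\in I}V_i$ be an orthogonal
direct sum, with dimension vector $n=(n_i)$. We write
$|\alpha|=\sum_i\alpha_i$ for a dimension vector $\alpha$, and we set
$N=|n|=\dim V$. A subspace of $V$ is {\it graded} if it is a sum of
subspaces of the $V_i$, and an operator is graded if it preserves each
$V_i$.

A {\it representation} of $Q$ on $V$ is a family $T=(T_a)$ of linear
maps $T_a:V_{t(a)}\rightarrow V_{h(a)}$. We regard each $T_a$ as an
operator on $V$ which vanishes on the other summands. On the space
$\Rep$ of representations we use the norm and the real scalar product
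\begin{equation} \nonumber
\|T\|=\max_a\|T_a\| \ , \qquad
\la S,T\ra={\rm Re}\sum_a\tr(S_a^*T_a) \ .
\end{equation}
The family $T^*=(T_a^*)$ is a representation of the opposite quiver.
Let $\Herm$ be the space of graded hermitian operators of trace zero.

\begin{definition}
The {\it moment map} of $Q$ on $V$ is the map
$\mu:\Rep\rightarrow\Herm$ given by
\begin{equation} \nonumber
\mu(T)=\sum_a[T_a,T_a^*] \ .
\end{equation}
\end{definition}

\subsection{Wild dimension vectors}

We denote by $b$ the opposite of the Euler form of $Q$,
\begin{equation} \nonumber
b(\alpha,\beta)=\sum_a\alpha_{t(a)}\beta_{h(a)}-\sum_i\alpha_i\beta_i \ .
\end{equation}

\begin{definition} \label{wild}
Let $\kappa>0$. The dimension vector $n$ is {\it $\kappa$-wild} if
\begin{equation} \nonumber
b(\alpha,n-\alpha)\geq\kappa\,|\alpha|\,|n-\alpha|
\end{equation}
for every dimension vector $\alpha$ such that $0\leq\alpha_i\leq n_i$
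for all $i$.
\end{definition}

Exchanging $\alpha$ and $n-\alpha$, we see that this condition is the
same for $Q$ and for its opposite.

\begin{example} \label{loops}
If $Q$ has one vertex and $d$ loops, then
$b(\alpha,\beta)=(d-1)\alpha\beta$, so every dimension is $1$-wild when
$d\geq2$. More generally, every dimension vector is $1$-wild if there
are two loops at each vertex and an arrow from each vertex to every
other one.
\end{example}

A quiver is {\it symmetric} if it has as many arrows from $i$ to $j$ as
from $j$ to $i$. The double of any quiver is symmetric. Let $(e_i)$ be
the standard basis of $\mathbb{Z}^I$. The {\it fundamental region} of a
symmetric quiver is the cone defined by $n_i\geq0$ and $b(e_i,n)\geq0$,
for all $i$. The following proposition is a quantitative form of a
computation of Kac \cite{Kac}.

\begin{proposition} \label{symmetric}
Let $Q$ be connected and symmetric, and let $\eta>0$. If
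$n_i\geq\eta N$ and $b(e_i,n)\geq\eta N$ for all $i$, then $n$ is
$\kappa$-wild with $\kappa=\eta^2/|I|$.
\end{proposition}

\begin{proof}
We may assume that $N>0$, and we set $y_i=\alpha_i/n_i\in[0,1]$. We use
the identity
\begin{equation} \label{identity}
y_i(1-y_j)+y_j(1-y_i)=y_i(1-y_i)+y_j(1-y_j)+(y_i-y_j)^2 .
\end{equation}
Since $Q$ is symmetric, it yields
\begin{equation} \nonumber
b(\alpha,n-\alpha)=\sum_i n_i\,b(e_i,n)\,y_i(1-y_i)
+\frac12\sum_a n_{t(a)}n_{h(a)}(y_{t(a)}-y_{h(a)})^2 .
\end{equation}
Hence $b(\alpha,n-\alpha)\geq\eta^2N^2\Sigma$, where
\begin{equation} \nonumber
\Sigma=\sum_i y_i(1-y_i)+\frac12\sum_a(y_{t(a)}-y_{h(a)})^2 .
\end{equation}
By \eqref{identity} and the Cauchy--Schwarz inequality along a simple
path from $i$ to $j$, we have $y_i(1-y_j)\leq|I|\,\Sigma$ for all $i,j$.
Therefore
$|\alpha|\,|n-\alpha|=\sum_{i,j}n_in_jy_i(1-y_j)\leq|I|N^2\Sigma$.
\end{proof}

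\begin{example}
For the double of the path with three vertices, the multiples of
$(2,3,2)$ satisfy the hypothesis with $\eta=1/7$. Thus loops are not
needed.
\end{example}

\subsection{Obstructions}

The next three examples show what can go wrong in the absence of
wildness.

\begin{example} \label{oneloop}
For one vertex and one loop, $\mu$ is not open. Let
$T={\rm diag}(1,-1)$, so that $\mu(T)=0$, and assume that $\mu(S)=tT$
with $t\neq0$. Since $\tr(S[S,S^*])=0$, we obtain $\tr(ST)=0$, whence
$\|S-T\|\geq1$, however small $t$ is.
\end{example}

\begin{example}
Let $Q$ be symmetric, and assume that $b(e_i,n)<0$ at a vertex with
$0<n_i<N$. Then $\sum_{h(a)=i}T_aT_a^*$ has rank less than $n_i$, so
$\mu(T)$ is never positive definite on $V_i$. Thus $\mu$ is not even
surjective.
\end{example}

\begin{example}
The analogue of Lin's theorem can also fail. Let $Q$ have two vertices,
a loop at each of them, and one arrow $a$ from the first to the second.
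Let $V_1=V_2=\C^m$, with basis $v_1,\dots,v_m$, and define
$Av_j=\sqrt{j/m}\;v_{j+1}$ for $j<m$, and $Av_m=0$. We place $A$ on the
first loop, $A^*$ on the second, and the projection onto $\C v_m$ on
$a$. Then $\mu(T)$ is equal to $-1/m$ on $V_1$ and to $1/m$ on $V_2$.
But if $\mu(S)=0$, the trace over $V_2$ shows that $S_a=0$, so that
$\|S-T\|\geq1$.
\end{example}

\section{Expanding representations}

In this section we show that a bounded perturbation destroys all the
approximately invariant subspaces of a representation. Because no bound
on the representation is assumed, a union bound over a fine net of
subspaces is not available. We use a coarse net, together with the
algebraic nature of the problem on each of its cells.

\subsection{Gaussian vectors and polynomial maps}

We recall Warren's theorem \cite[Theorem 3]{Wa}: if $M\geq k\geq1$, then
$M$ real polynomials of degree at most $D\geq1$ in $k$ variables realize
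at most $(4eDM/k)^k$ sequences of nonzero signs.

\begin{proposition} \label{smallball}
Let $f:\R^k\rightarrow\R^u$ be a polynomial map of degree at most $3$,
where $0\leq k\leq u$, and let $G$ be a standard Gaussian vector in
$\R^u$. For every integer $L\geq3$ and every real $j\geq0$, the
probability that $|G-f(x)|^2\leq j/L^2$ for some $x\in\R^k$ is at most
$400^u\,L^{k+j-u}$.
\end{proposition}

\begin{proof}
We divide $\R$, at points $t_1<\dots<t_{L-1}$, into $L$ intervals of
Gaussian measure $1/L$, each containing its finite left endpoint. Each
interval has length greater than $1/L$. The {\it type} of a vector in
$\R^u$ is the list of the intervals containing its coordinates.

Let $k\geq1$, and choose one point $x$ for each type that occurs among
the values $f(x)$. For small $\eta>0$, these points give distinct
sequences of nonzero signs to the $u(L-1)$ polynomials $f_i-t_l+\eta$.
Since $(u/k)^k\leq2^u$, Warren's theorem bounds the number of types by
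\begin{equation} \nonumber
(12e\,uL/k)^k\leq66^uL^k .
\end{equation}
This bound is trivially valid for $k=0$.

If $|G-f(x)|^2\leq j/L^2$, then at least $u-j$ coordinates of $G$ are
within $1/L$ of those of $f(x)$. Each of these lies in the interval
prescribed by the type of $f(x)$ or in an adjacent one. For a given type
and a given set of at least $u-j$ coordinates, this has probability at
most $3^uL^{j-u}$. There are at most $2^u$ such sets, and
$66\cdot3\cdot2\leq400$.
\end{proof}

\subsection{Charts on flag manifolds}

Let $V=V^1\oplus V^2\oplus V^3$ be a graded orthogonal decomposition,
with projections $P_1,P_2,P_3$. We call an operator $g$
{\it unitriangular} if it is graded, $P_jgP_j=P_j$ for all $j$, and
$P_jgP_l=0$ for $j<l$.

\begin{proposition} \label{charts}
Let $\alpha+\sigma+\beta=n$ be dimension vectors, with $m=|\alpha|\geq1$
and $|\sigma|\leq m$. There is a family of at most $9^{4mN}$ graded
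orthogonal decompositions, with dimension vectors $\alpha,\sigma,\beta$,
which has the following property. For any graded subspaces $E\subset F$
with dimension vectors $\alpha$ and $\alpha+\sigma$, there are a
decomposition in the family and a unitriangular operator $g$ such that
\begin{equation} \nonumber
\|P_3g^{-1}SgP_1\|\leq4\,\|P_{F^\perp}SP_E\|
\end{equation}
for every operator $S$ on $V$.
\end{proposition}

\begin{proof}
A pair $E\subset F$ is the image of
$\C^\alpha\subset\C^\alpha\oplus\C^\sigma$ under a graded isometry into
$V$. These isometries lie in the unit ball of a normed space of real
dimension at most $4mN$. By comparison of volumes, a maximal
$1/4$-separated set of them has at most $9^{4mN}$ elements. Each element
defines a decomposition, and for any $E\subset F$ one of these
decompositions satisfies
\begin{equation} \nonumber
\|P_E-P_1\|\leq1/2 \ , \qquad \|P_{F^\perp}-P_3\|\leq1/2 \ .
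\end{equation}
Then $P_1:E\rightarrow V^1$ and $P_1+P_2:F\rightarrow V^1\oplus V^2$ are
isomorphisms whose inverses have norm at most $2$. We define $g$ to be
the first inverse on $V^1$, the second inverse on $V^2$, and the
identity on $V^3$. This operator is unitriangular, $gV^1=E$,
$g(V^1\oplus V^2)=F$, and $\|gP_1\|\leq2$.

The operator $\Pi=P_3g^{-1}$ is the projection onto $V^3$ along $F$.
Since $P_{F^\perp}\Pi=P_{F^\perp}$, and $|P_{F^\perp}w|\geq|w|/2$ for
$w\in V^3$, we have $\|\Pi\|\leq2$. Finally,
$P_3g^{-1}SgP_1=\Pi\,(P_{F^\perp}SP_E)\,gP_1$.
\end{proof}

\subsection{Expansion by a bounded perturbation}

\begin{definition}
Let $0<c\leq1/2$ and $\gamma>0$. A representation $S$ is
{\it $(c,\gamma)$-expanding} if, for all graded subspaces $E\subset F$
such that $0<\dim E\leq N/2$ and $\dim F\leq(1+c)\dim E$,
\begin{equation} \nonumber
\max_a\|P_{F^\perp}S_aP_E\|>\gamma \qquad \text{and} \qquad
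\max_a\|P_{F^\perp}S_a^*P_E\|>\gamma \ .
\end{equation}
\end{definition}

\begin{theorem} \label{expansion}
For every quiver $Q$ and every $\kappa>0$ there are constants $c$ and
$\gamma$ with the following property. If $n$ is $\kappa$-wild and
$N\geq2$, then for every $T\in\Rep$ there exists $Z\in\Rep$ such that
$\|Z\|\leq16r$ and $T+Z$ is $(c,\gamma)$-expanding.
\end{theorem}

\begin{proof}
We may assume that $\kappa\leq1$, and the hypothesis implies that
$r\geq1$. We choose an integer $L\geq3$ such that
\begin{equation} \label{choiceL}
4^{|I|}\cdot9^4\cdot400^{2r}\,L^{-\kappa/4}\leq1/4 \ ,
\end{equation}
and we set
\begin{equation} \nonumber
c=\frac{\kappa}{4(r+1)} \ , \qquad
\gamma=\frac{\sqrt{\kappa}}{8L\sqrt{r}} \ .
\end{equation}
Let $G$ be a standard Gaussian vector in the Euclidean space $\Rep$, and
let $Z=G/\sqrt{N}$ and $S=T+Z$. A real standard Gaussian $p\times q$
matrix has expected norm at most $\sqrt p+\sqrt q$
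\cite[Theorem II.13]{DS}. Thus each $\|Z_a\|$ has expectation at most
$4$, and $\|Z\|>16r$ with probability at most $1/4$.

We now fix dimension vectors $\alpha+\sigma+\beta=n$ such that
$1\leq m=|\alpha|\leq N/2$ and $|\sigma|\leq cm$, and one of the
decompositions of Proposition \ref{charts}. The family of blocks
$G'=(P_3G_aP_1)_a$ has $u$ complex entries, and a unitriangular operator
has $k$ free complex entries, where
\begin{equation} \nonumber
u=\sum_a\alpha_{t(a)}\beta_{h(a)} \ , \qquad
k=\sum_i\alpha_i(n_i-\alpha_i)+\sum_i\sigma_i\beta_i \ .
\end{equation}
We have $u\leq rmN$ and, because $n$ is $\kappa$-wild,
\begin{multline} \label{count}
u-k=b(\alpha,n-\alpha)-\sum_a\alpha_{t(a)}\sigma_{h(a)}
-\sum_i\sigma_i\beta_i \\
\geq\Big(\frac{\kappa}{2}-(r+1)c\Big)mN=\frac{\kappa mN}{4} \ .
\end{multline}

For unitriangular $g$, we have $P_3g^{-1}P_3=P_3$ and $P_1gP_1=P_1$.
Therefore
\begin{equation} \nonumber
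\sqrt N\,\big(P_3g^{-1}S_agP_1\big)_a=G'-f(g) \ ,
\end{equation}
where the map $f$ depends only on $T$ and on the other blocks of $G$,
which are independent of $G'$. Since $(g-1)^3=0$, the map $f$ is
polynomial of degree at most $3$ in the entries of $g$.

Assume that $\|P_3g^{-1}S_agP_1\|\leq4\gamma$ for some $g$ and for all
$a$. These operators have rank at most $m$, so
\begin{equation} \nonumber
|G'-f(g)|^2\leq16r\gamma^2mN=j/L^2 \ , \qquad
\text{where } j=\kappa mN/4 \ .
\end{equation}
We condition on the other blocks of $G$ and apply Proposition
\ref{smallball} in the real dimensions $2k$ and $2u$. By \eqref{count},
the event under consideration has probability at most
$(400^{2r}L^{-\kappa/4})^{mN}$.

For each $m$ there are at most $(m+1)^{2|I|}\leq4^{|I|m}$ choices of
$\alpha$ and $\sigma$, and for each of these there are at most $9^{4mN}$
decompositions. By Proposition \ref{charts} and \eqref{choiceL}, the
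first inequality in the definition of an expanding representation fails
for some $E\subset F$ with probability at most
$\sum_{m\geq1}4^{-mN}<1/4$. The same bound holds for the second
inequality, by the same argument applied to the opposite quiver.
Thus $Z$ has all the required properties with positive probability.
\end{proof}

\section{The components of the moment map}

For $X\in\Herm$, the component $\tr(X\mu(S))$ of the moment map is an
indefinite quadratic form in $S$. In this section we estimate its
derivative, at an expanding representation, in the directions where the
form is nonnegative.

\subsection{Triangular representations}

For $X\in\Herm$ we define a self-adjoint operator $D_X$ on $\Rep$ by
$(D_XK)_a=[X,K_a]$. Then
\begin{equation} \label{component}
\tr(X\mu(S))=\la S,D_XS\ra \ .
\end{equation}
Let $v_1,\dots,v_N$ be an orthonormal basis of eigenvectors of $X$, each
lying in some $V_i$, with eigenvalues $x_1\leq\dots\leq x_N$. In this
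basis $D_X$ multiplies the $(p,q)$ entry of each $K_a$ by $x_p-x_q$.
We write $D_X=D_X^+-D_X^-$ for the decomposition into positive and
negative parts. Both parts depend continuously on $X$.

\begin{definition}
A representation $K$ is {\it $X$-triangular} if $D_X^-K=0$, that is, if
the $(p,q)$ entry of each $K_a$ vanishes whenever $x_p<x_q$.
\end{definition}

We shall measure $X$ by the norm
\begin{equation} \nonumber
\|X\|_*=\min_{t\in\R}\|X-t\|_1 \ .
\end{equation}

\begin{proposition} \label{cost}
For $X,H\in\Herm$ and $Z\in\Rep$,
\begin{equation} \nonumber
\tr(XH)\leq\|H\|\,\|X\|_* \ , \qquad
\la Z,D_X^+Z\ra\leq2r\|Z\|^2\,\|X\|_* \ .
\end{equation}
\end{proposition}

\begin{proof}
The first inequality holds because $\tr(XH)=\tr((X-t)H)$. For the
second, we have
\begin{equation} \nonumber
\la Z,D_X^+Z\ra\leq\sum_a\sum_{p,q}
\big(|x_p-t|+|x_q-t|\big)\,|(Z_a)_{pq}|^2 ,
\end{equation}
and each row and each column of $Z_a$ has length at most $\|Z\|$.
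\end{proof}

\subsection{The derivative in triangular directions}

We set $\phi(M)=\sum_js_j(M)^{1/2}$. By the inequality of Rotfel'd and
McCarthy \cite{Rot}, \cite{Mc},
\begin{equation} \label{subadd}
\phi(M+M')\leq\phi(M)+\phi(M') \ .
\end{equation}
Moreover, $\phi(AMB)\leq\|A\|^{1/2}\phi(M)\|B\|^{1/2}$. The next
proposition is an elementary instance of the control of singular values
by a Sylvester equation (see \cite{BT}).

\begin{proposition} \label{sylvester}
Let $X_1$ and $X_2$ be hermitian operators such that $0\leq X_1\leq w$
and $X_2\geq W$, where $0\leq w\leq W$. Then, for any $M$,
\begin{equation} \nonumber
(W-w)\,\phi(M)\leq2\sqrt W\,\phi(X_2M-MX_1) \ .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $W>0$. Let $B=X_2M-MX_1$. Then
$M=X_2^{-1}B+X_2^{-1}MX_1$, and \eqref{subadd} gives
$(\sqrt W-\sqrt w)\,\phi(M)\leq\phi(B)$. It remains to multiply by
$\sqrt W+\sqrt w$.
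\end{proof}

We shall also use Hardy's inequality \cite[Theorem 326]{HLP}: the
sequence of averages $(z_1+\dots+z_m)/m$ has $\ell^2$-norm at most twice
that of the sequence $(z_j)$.

\begin{theorem} \label{gain}
Let $N\geq2$ and let $S$ be $(c,\gamma)$-expanding. For every
$X\in\Herm$ there is an $X$-triangular representation $K$ such that
$\|K\|\leq1$ and
\begin{equation} \nonumber
\la K,D_XS\ra\geq\theta\,\|X\|_* \ , \qquad \text{where }
\theta=\frac{(c/4)^5\gamma}{768\,r} \ .
\end{equation}
\end{theorem}

\begin{proof}
Let $\nu$ be the norm of the linear form $K\mapsto\la K,D_XS\ra$ on the
subspace of $X$-triangular representations. We must bound $\nu$ from
below. By the Hahn--Banach theorem this form extends to $\Rep$ with the
same norm. Thus there exists $Y\in\Rep$ such that
\begin{equation} \label{dual}
\sum_a\|Y_a\|_1=\nu \ , \qquad
(Y_a)_{pq}=(x_p-x_q)(S_a)_{pq} \ \text{ whenever } x_p\geq x_q \ .
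\end{equation}

Let $t$ be a median eigenvalue of $X$, so that at most $N/2$ of the
$x_p$ are less than $t$, and at most $N/2$ are greater than $t$. We set
$\Delta=\|X-t\|_1\geq\|X\|_*$. Replacing $Q,S,X,K$ by the opposite
quiver, $S^*,-X,K^*$ changes neither the hypothesis nor $\nu$. We may
therefore assume that $\sum_{x_p<t}(t-x_p)\geq\Delta/2$. Summation by
parts then gives
\begin{equation} \label{half}
\sum_{1\leq j\leq N/2}j\,(x_{j+1}-x_j)\geq\Delta/2 \ .
\end{equation}

We first obtain an inequality for each integer $m$ such that
$1\leq m\leq N/2$. Let $\e=c/4$ and $l=\lfloor\e m\rfloor$, so that
$l<m$ and $m+l<N$. We consider the graded subspaces
\begin{equation} \nonumber
E={\rm span}(v_{l+1},\dots,v_m) \ , \qquad
F={\rm span}(v_1,\dots,v_{m+l}) \ ,
\end{equation}
and the maps $M_a=P_{F^\perp}S_aP_E$ from $E$ to $F^\perp$. We claim
that these maps have, in total, more than $\e m$ singular values greater
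than $\gamma$. Otherwise, we add the corresponding left singular vectors
to $F$. Those of $M_a$ lie in $V_{h(a)}$, so we obtain a graded subspace
$F'\supset E$. It satisfies $\|P_{F'^\perp}S_aP_E\|\leq\gamma$ for all
$a$, and
\begin{equation} \nonumber
\dim F'\leq(1+2\e)m\leq(1+c)(1-\e)m\leq(1+c)\dim E \ ,
\end{equation}
contrary to the hypothesis on $S$. The claim implies that
\begin{equation} \label{many}
\sum_a\phi(M_a)\geq\e m\sqrt\gamma \ .
\end{equation}

Let $X_1$ and $X_2$ be the restrictions of $X-x_{l+1}$ to $E$ and to
$F^\perp$, and set
\begin{equation} \nonumber
g_m=x_{m+l+1}-x_m \ , \qquad W_m=x_{m+l+1}-x_{l+1} \ .
\end{equation}
Then $0\leq X_1\leq W_m-g_m$ and $X_2\geq W_m$. By \eqref{dual},
$X_2M_a-M_aX_1=P_{F^\perp}Y_aP_E$. This operator has rank at most $m$,
and its singular values are bounded by those of $Y_a$. From
\eqref{many} and Proposition \ref{sylvester} we obtain
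\begin{equation} \label{scale}
\e\sqrt\gamma\;g_m\leq2\sqrt{W_m}\;A_m \ , \qquad \text{where }
A_m=\sum_a\frac1m\sum_{j\leq m}s_j(Y_a)^{1/2} .
\end{equation}

We now sum over $m$. By Hardy's inequality and \eqref{dual},
\begin{equation} \label{sumA}
\Big(\sum_mA_m^2\Big)^{1/2}\leq2\sum_a\|Y_a\|_1^{1/2}\leq2\sqrt{r\nu} \ .
\end{equation}
The map $m\mapsto m+\lfloor\e m\rfloor$ is injective, and
$m\mapsto\lfloor\e m\rfloor$ takes each value at most
$\lceil1/\e\rceil$ times. Since
$W_m\leq|x_{m+l+1}-t|+|x_{l+1}-t|$, it follows that
\begin{equation} \label{sumW}
\sum_mW_m\leq3\Delta/\e \ .
\end{equation}
For $j\leq N/2$, the gap $x_{j+1}-x_j$ contributes to $g_m$ whenever
$j/(1+\e)\leq m\leq j$, and there are at least $\e j/2$ such integers
$m$. By \eqref{half},
\begin{equation} \label{sumg}
\sum_mg_m\geq\e\Delta/4 \ .
\end{equation}
Summing \eqref{scale} and applying the Cauchy--Schwarz inequality
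together with \eqref{sumA}, \eqref{sumW} and \eqref{sumg}, we find that
\begin{equation} \nonumber
\e^2\sqrt\gamma\,\Delta/4\leq4\sqrt{3r\nu\Delta/\e} \ .
\end{equation}
Thus $\nu\geq\theta\Delta\geq\theta\|X\|_*$.
\end{proof}

\section{Openness of the moment map}

The preceding results allow us to increase any one component of the
moment map by a bounded change of the representation. In this section we
pass from one component to all of them at once, and we then return to
sums of commutators.

\subsection{A concave lower bound}

We fix $T,Z\in\Rep$. For $X\in\Herm$ and $K\in\Rep$, we define
\begin{equation} \label{Phi}
\Phi(X,K)=\tr\big(X(\mu(T+K)-\mu(T))\big)-\la K-Z,D_X^+(K-Z)\ra \ .
\end{equation}
This amounts to replacing the convex part of the quadratic form
\eqref{component} by its tangent at $T+Z$, a standard device in
optimization (see, {\it e.g.}, \cite{YR}).

\begin{proposition} \label{concave}
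The function $\Phi$ is continuous, it is concave in $K$, and
\begin{equation} \nonumber
\Phi(X,K)\leq\tr\big(X(\mu(T+K)-\mu(T))\big) \ .
\end{equation}
If $K$ is $X$-triangular, then
\begin{equation} \nonumber
\Phi(X,K)=2\la K,D_X(T+Z)\ra-\la Z,D_X^+Z\ra \ .
\end{equation}
\end{proposition}

\begin{proof}
The continuity and the inequality follow from \eqref{Phi}. Expanding by
means of \eqref{component}, we obtain
\begin{equation} \nonumber
\Phi(X,K)=2\la K,D_XT+D_X^+Z\ra-\la K,D_X^-K\ra-\la Z,D_X^+Z\ra \ ,
\end{equation}
which is concave in $K$. If $D_X^-K=0$, the second term vanishes and
$\la K,D_X^+Z\ra=\la K,D_XZ\ra$.
\end{proof}

\subsection{The openness theorem}

We recall Kakutani's theorem \cite{Kak}: a set-valued map from a
nonempty compact convex subset of a Euclidean space to itself, with
closed graph and nonempty convex values, has a fixed point.

\begin{theorem} \label{main}
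For every finite quiver $Q$ and every $\kappa>0$ there is a constant $C$
with the following property. If the dimension vector of $V$ is
$\kappa$-wild, then for all $T\in\Rep$ and $H\in\Herm$ there exists
$K\in\Rep$ such that
\begin{equation} \nonumber
\mu(T+K)=\mu(T)+H \ , \qquad \|K\|\leq C\|H\|^{1/2} .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $H\neq0$, so that $N\geq2$. Since $\mu$ is quadratic
and $T$ is arbitrary, we may rescale and assume that $\|H\|=1$. We
choose $Z$ by Theorem \ref{expansion}, we let $\theta$ be the constant
of Theorem \ref{gain}, and we set
\begin{equation} \nonumber
C=\frac{1+2r(16r)^2}{2\theta} \ .
\end{equation}
This number depends only on $Q$ and $\kappa$. Let $\mathcal B$ be the
ball $\|K\|\leq C$ in $\Rep$. For $X\in\Herm$, we apply Theorem
\ref{gain} to $S=T+Z$ and multiply the resulting representation by $C$.
Propositions \ref{concave} and \ref{cost} then show that
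\begin{equation} \label{value}
\max_{K\in\mathcal B}\Phi(X,K)\geq
\big(2C\theta-2r(16r)^2\big)\|X\|_*=\|X\|_*\geq\tr(XH) \ .
\end{equation}

Let $\mathcal U$ be the ball $\|X\|_2\leq1$ in $\Herm$, and let
\begin{equation} \nonumber
R(K)=\mu(T+K)-\mu(T)-H\in\Herm \ .
\end{equation}
To $(X,K)\in\mathcal U\times\mathcal B$ we associate the set of pairs
$(X',K')$ such that $X'$ minimizes $\tr(X'R(K))$ on $\mathcal U$ and
$K'$ maximizes $\Phi(X,K')$ on $\mathcal B$. This set is nonempty, and
it is convex because the first function is linear and the second is
concave. By continuity, the graph is closed. Hence there is a fixed
point $(X,K)$.

By the minimizing property of $X$, we have $\tr(XR(K))=-\|R(K)\|_2$.
By Proposition \ref{concave}, the maximizing property of $K$ and
\eqref{value},
\begin{equation} \nonumber
\tr(XR(K))\geq\Phi(X,K)-\tr(XH)\geq0 \ .
\end{equation}
Therefore $R(K)=0$.
\end{proof}

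In particular, all the fibers of $\mu$ are nonempty, and the Hausdorff
distance between $\mu^{-1}(H)$ and $\mu^{-1}(H')$ is at most
$C\|H-H'\|^{1/2}$. By Proposition \ref{symmetric}, for a connected
symmetric quiver this holds with one constant for all the dimension
vectors in a closed subcone of the interior of the fundamental region.

\begin{remark}
The exponent $1/2$ cannot be increased, since $\|\mu(K)\|\leq r\|K\|^2$.
We have not tried to optimize $C$, and the proof does not provide an
efficient algorithm for finding $K$.
\end{remark}

\subsection{Sums of self-commutators}

We now specialize to the quiver with one vertex.

\begin{theorem} \label{sums}
There is an absolute constant $C$ with the following property. Let
$d\geq2$, let $T_1,\dots,T_d$ be complex matrices of any size $N$, and
let $H$ be a traceless hermitian matrix of size $N$. Then there are
matrices $S_1,\dots,S_d$ of size $N$, with $S_j=T_j$ for $j>2$, such that
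\begin{equation} \nonumber
\sum_j[S_j,S_j^*]=H \ , \qquad
\max_j\|S_j-T_j\|\leq C\,\Big\|\sum_j[T_j,T_j^*]-H\Big\|^{1/2} .
\end{equation}
\end{theorem}

\begin{proof}
By Example \ref{loops}, Theorem \ref{main} applies to the quiver with
two loops, with $\kappa=1$. We apply it to $(T_1,T_2)$ and to the
traceless hermitian matrix $H-\sum_j[T_j,T_j^*]$.
\end{proof}

For $d=1$ this statement is false, by Example \ref{oneloop}, but its
special case $H=0$ is the theorem of Kachkovskiy and Safarov \cite{KS}.
Together, the two results answer the question raised in the
Introduction. We state the answer in its hermitian form.

\begin{corollary}
There is an absolute constant $C$ such that, for all $d\geq1$ and all
hermitian matrices $A_1,B_1,\dots,A_d,B_d$ satisfying
$\|\sum_j[A_j,B_j]\|\leq\delta$, there are hermitian matrices
$A'_j,B'_j$ of the same size with
\begin{equation} \nonumber
\sum_j[A'_j,B'_j]=0 \ , \qquad
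\|A'_j-A_j\|\leq C\sqrt\delta \ , \qquad
\|B'_j-B_j\|\leq C\sqrt\delta \ .
\end{equation}
The exponent of $\delta$ is optimal.
\end{corollary}

\begin{proof}
If $T_j=A_j+iB_j$, then $[T_j,T_j^*]=-2i[A_j,B_j]$. We apply Theorem
\ref{sums} with $H=0$ if $d\geq2$, and \cite{KS} if $d=1$, and we take
real and imaginary parts. The solutions of $\sum_j[A_j,B_j]=0$ form a
closed cone. If a fixed tuple outside this cone is multiplied by $t>0$,
its distance to the cone is multiplied by $t$, while $\sum_j[A_j,B_j]$
is multiplied by $t^2$. This proves the last assertion.
\end{proof}

Finally, we give an application in infinite dimensions. A tuple of
bounded operators on a separable Hilbert space is {\it quasidiagonal} if
it is a compact perturbation of a tuple which is block diagonal for some
orthogonal decomposition into finite-dimensional subspaces.

\begin{corollary}
Let $(T_1,\dots,T_d)$, $d\geq2$, be quasidiagonal, and assume that
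$\sum_j[T_j,T_j^*]$ is compact. Then it has a compact perturbation
$(S_1,\dots,S_d)$ such that $\sum_j[S_j,S_j^*]=0$.
\end{corollary}

\begin{proof}
We may assume that the tuple is block diagonal. The norms of the blocks
of $\sum_j[T_j,T_j^*]$ then tend to zero. We apply Theorem \ref{sums} to
each block, with $H=0$. Since the constant does not depend on the size
of the block, the norms of the corrections tend to zero, and their
direct sum is compact.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM} A. Alekseev, A. Malkin and E. Meinrenken,
{\it Lie group valued moment maps}, J. Differential Geom. {\bf 48}
(1998), 445--495.

\bibitem{BT} B. Beckermann and A. Townsend, {\it On the singular values
of matrices with displacement structure}, SIAM J. Matrix Anal. Appl.
{\bf 38} (2017), 1227--1248.

\bibitem{Ch} M.-D. Choi, {\it Almost commuting matrices need not be
nearly commuting}, Proc. Amer. Math. Soc. {\bf 102} (1988), 529--533.

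\bibitem{Da} K. R. Davidson, {\it Almost commuting Hermitian matrices},
Math. Scand. {\bf 56} (1985), 222--240.

\bibitem{DS} K. R. Davidson and S. J. Szarek, {\it Local operator
theory, random matrices and Banach spaces}, in Handbook of the Geometry
of Banach Spaces, Vol. I, North-Holland, 2001, 317--366.

\bibitem{FR} P. Friis and M. R{\o}rdam, {\it Almost commuting
self-adjoint matrices -- a short proof of Huaxin Lin's theorem},
J. Reine Angew. Math. {\bf 479} (1996), 121--131.

\bibitem{Ha} P. R. Halmos, {\it Some unsolved problems of unknown depth
about operators on Hilbert space}, Proc. Roy. Soc. Edinburgh Sect. A
{\bf 76} (1976), 67--76.

\bibitem{HM} L. Hamilton and A. Moitra, {\it The Paulsen problem made
simple}, Israel J. Math. {\bf 246} (2021), 299--313.

\bibitem{HLP} G. H. Hardy, J. E. Littlewood and G. P\'olya,
{\it Inequalities}, 2nd ed., Cambridge University Press, 1952.

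\bibitem{Has} M. B. Hastings, {\it Making almost commuting matrices
commute}, Comm. Math. Phys. {\bf 291} (2009), 321--345.

\bibitem{Kac} V. G. Kac, {\it Infinite root systems, representations of
graphs and invariant theory}, Invent. Math. {\bf 56} (1980), 57--92.

\bibitem{KS} I. Kachkovskiy and Yu. Safarov, {\it Distance to normal
elements in $C^*$-algebras of real rank zero}, J. Amer. Math. Soc.
{\bf 29} (2016), 61--80.

\bibitem{Kak} S. Kakutani, {\it A generalization of Brouwer's fixed
point theorem}, Duke Math. J. {\bf 8} (1941), 457--459.

\bibitem{Kaz} D. Kazhdan, {\it On $\varepsilon$-representations},
Israel J. Math. {\bf 43} (1982), 315--323.

\bibitem{Ki} A. D. King, {\it Moduli of representations of finite
dimensional algebras}, Quart. J. Math. Oxford {\bf 45} (1994), 515--530.

\bibitem{KLLR} T. C. Kwok, L. C. Lau, Y. T. Lee and A. Ramachandran,
{\it The Paulsen problem, continuous operator scaling, and smoothed
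analysis}, Proc. 50th ACM Symposium on Theory of Computing, 2018,
182--189.

\bibitem{KLR} T. C. Kwok, L. C. Lau and A. Ramachandran, {\it Spectral
analysis of matrix scaling and operator scaling}, SIAM J. Comput.
{\bf 50} (2021), 1034--1102.

\bibitem{Lin} H. Lin, {\it Almost commuting selfadjoint matrices and
applications}, in Operator Algebras and their Applications, Fields Inst.
Commun. {\bf 13}, Amer. Math. Soc., 1997, 193--233.

\bibitem{LZ} A. Lubotzky and E. Zelmanov, {\it Dimension expanders},
J. Algebra {\bf 319} (2008), 730--738.

\bibitem{Mc} C. A. McCarthy, {\it $c_p$}, Israel J. Math. {\bf 5}
(1967), 249--271.

\bibitem{Re} M. Reineke, {\it Dimension expanders via quiver
representations}, J. Comb. Algebra {\bf 8} (2024), 111--119.

\bibitem{Ro} P. Rosenthal, {\it Are almost commuting matrices near
commuting matrices?}, Amer. Math. Monthly {\bf 76} (1969), 925--926.

\bibitem{Rot} S. Yu. Rotfel'd, {\it Remarks on the singular numbers of a
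sum of completely continuous operators}, Funct. Anal. Appl. {\bf 1}
(1967), 252--253.

\bibitem{Vo} D. Voiculescu, {\it Asymptotically commuting finite rank
unitary operators without commuting approximants}, Acta Sci. Math.
(Szeged) {\bf 45} (1983), 429--431.

\bibitem{Wa} H. E. Warren, {\it Lower bounds for approximation by
nonlinear manifolds}, Trans. Amer. Math. Soc. {\bf 133} (1968),
167--178.

\bibitem{Wi} R. Willett, {\it Conditional representation stability,
classification of $*$-homomorphisms, and relative eta invariants},
arXiv:2408.13350.

\bibitem{YR} A. L. Yuille and A. Rangarajan, {\it The concave-convex
procedure}, Neural Comput. {\bf 15} (2003), 915--936.

\end{thebibliography}

\end{document}
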